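\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\expect}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Analytic Wegner estimates]{Analytic Wegner estimates and the singularities of the density of states}
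\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the Anderson model on $\Z^d$ with an arbitrary single-site distribution $\mu$, we prove that the analytic singular support of the density of states is contained in that of $\mu$ plus $[-2d,2d]$. Outside this set the averaged Green function continues across the real axis and decays exponentially. Nothing is assumed about the strength of the disorder or the spectral type. The result follows from an abstract theorem on graphs of bounded degree, which we also apply to the Bethe lattice and to quantum graphs with random vertex coupling.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\textbf{Background.} A Wegner estimate passes regularity from the distribution of the disorder to the averaged spectral measure. Wegner \cite{W} showed that a bounded single-site density gives a bounded density of states, so that the latter cannot diverge at a mobility edge. Abstract versions, such as those of Sabri \cite{Sab}, pass on a general modulus of continuity. These bounds hold at every disorder, but they stop at Lipschitz continuity of the integrated density of states.

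The question behind them goes back to Edwards and Thouless \cite{ET}: where can the density of states be singular at all? For Cauchy disorder it is explicit and analytic \cite{Ll,KK}. For general distributions in dimension $d\ge2$, analyticity has been obtained from convergent expansions. These need large disorder, or energies away from the free spectrum \cite{ET,CFS,BH,KKN,Fr}. At weak disorder and inside the band, analyticity of the density of states and decay of the averaged Green function are long-standing conjectures \cite{MPR,DR}.

\textbf{Results.} Let $\sing\nu$ be the complement of the largest open set on which a measure $\nu$ on $\R$ has a real analytic density. Let $A$ be the adjacency operator of $\Z^d$, let $V^\omega$ be an i.i.d. potential with distribution $\mu$, and let $\cN$ be the density of states measure of $A+V^\omega$. Kunz and Souillard \cite{KS} showed that $\supp\cN=\supp\mu+[-2d,2d]$. We prove that, \emph{for every probability measure $\mu$ and every $d$},
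\begin{equation}\label{eq:main}
\sing\cN\subseteq\sing\mu+[-2d,2d]\,.
\end{equation}
Thus every singularity of the density of states lies within half a bandwidth of a singularity of $\mu$. A mobility edge elsewhere leaves the density of states analytic. The distribution may have compact support, atoms or a singular continuous part. Its analytic part may have zeros and arbitrarily small mass.

Section~\ref{sec:abs} states the abstract results, and Section~\ref{sec:app} derives (\ref{eq:main}) and the other applications. The proofs are in Section~\ref{sec:proofs}. The appendix collects some facts on Herglotz functions.

\textbf{Notations.} We write $\HH$ for the open upper half-plane, $\hat\R=\R\cup\{\infty\}$ and $\hat\C=\C\cup\{\infty\}$. The unit circle is $\T$, and $\dd\tau$ is normalized Haar measure on any power of $\T$. A holomorphic function is \emph{Herglotz} if its imaginary part is non-negative. For a bounded operator, $\im T:=(T-T^*)/2i$.

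\textbf{Remark.} The constants come from a compactness argument and are not explicit. In particular, we do not obtain the scale $\lambda^2$ which \cite{MPR,DR} predict for the decay rate at small coupling $\lambda$. We also make no claim about the reverse inclusion in (\ref{eq:main}).

\section{Abstract Theorems}\label{sec:abs}

\subsection*{Hypotheses (A)}
\begin{enumerate}[1)]
\item $\cI$ is a finite or countable graph whose degrees are at most $D\ge1$.
\item $V^\omega$ is multiplication on $\ell^2(\cI)$ by i.i.d. real random variables $(\omega_\alpha)_{\alpha\in\cI}$ with distribution $\mu$.
\item $E\in\R$ and $K>0$ satisfy $[E-K,E+K]\cap\sing\mu=\emptyset$.
\end{enumerate}

A bounded operator $T$ on $\ell^2(\cI)$ is \emph{local} if $T(\alpha,\beta)=0$ unless $\alpha=\beta$ or $\alpha\sim\beta$. Any operator of finite range becomes local after adding edges. The main theorem allows $T$ to be non-self-adjoint. This will give analyticity in several parameters at once, as well as spatial decay.

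\begin{thm}\label{thm:1}
Assume Hypotheses \emph{(A)}. There is $\delta>0$, depending only on $(\mu,E,K,D)$, and a holomorphic operator-valued map $\cG$ on
\[
\mathcal T:=\{T\text{ local}:\ \|T\|<K+\delta,\ \|\im T\|<\delta\}
\]
such that $\|\cG(T)\|\le\delta^{-1}$ on $\mathcal T$, and
\[
\cG(T)=\expect\{(E-V^\omega-T)^{-1}\}
\]
whenever $T\in\mathcal T$ and $\im T\le-\varepsilon$ for some $\varepsilon>0$.
\end{thm}

The proof occupies Sections~\ref{sub:setting}--\ref{sub:proof1}. It has the following consequence, proved in Section~\ref{sub:proof2}.

\begin{thm}\label{thm:2}
Assume Hypotheses \emph{(A)} and let $H(\omega)=H_0+V^\omega$, where $H_0$ is local, self-adjoint and $\|H_0\|\le K$. Let $\delta$ be as above.
\begin{enumerate}[\rm(1)]
\item $\overline G(z):=\expect\{(H(\omega)-z)^{-1}\}$ continues holomorphically from $\HH$ to the disc $|z-E|<\delta$, and $\|\overline G(z)\|\le\delta^{-1}$ there.
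\item For each unit vector $\varphi$ there is a holomorphic function $n_\varphi$ on this disc, with $|n_\varphi|\le(\pi\delta)^{-1}$, such that
\[
\expect\{\langle\chi_I(H(\omega))\varphi,\varphi\rangle\}=\int_I n_\varphi(x)\,\dd x
\qquad\text{for all intervals }I\subset(E-\delta,E+\delta)\,.
\]
\item If $|z-E|<\delta/2$, then $|\overline G(z)(\alpha,\beta)|\le\delta^{-1}e^{-a\dist(\alpha,\beta)}$, where $a:=\ln(1+\frac{\delta}{4DK})$.
\end{enumerate}
\end{thm}

If $\cI$ is finite, summing (2) over a basis gives a Wegner estimate which is linear in $|\cI|$ and $|I|$. By Cauchy's inequalities, all derivatives of the mean eigenvalue density are also bounded linearly in the volume.

Adding a constant to $H_0$ puts the result in the following form. If $\sigma(H_0)\subseteq[e_-,e_+]$, then the conclusions hold at every
\begin{equation}\label{eq:general}
E\notin\sing\mu+[e_-,e_+]\,.
\end{equation}
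For this class of operators the excluded set is optimal, as $H_0=e\cdot\mathrm{Id}$ with $e\in[e_-,e_+]$ shows. The constants are uniform in $H_0$. Hence $H_0$ may contain a further bounded random potential with arbitrary correlations, provided it is independent of $\omega$.

Let us describe the proof. As in \cite{ET,CFS,KKN}, we begin by deforming the single-site integral into the complex plane. This replaces $\mu$ by a signed measure of total variation larger than one, and the difficulty is to avoid a factor exponential in the volume. We show that the negative part at one site is compensated by the averages at the surrounding sites, so that the integral over a block is a contraction (Lemma~\ref{lem:block}). The maximum principle on an analytic disc then reduces the full integral to integrals in which the signed measures occur only at well separated sites (Proposition~\ref{prp:product}).

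Trading disorder for absorption is Lloyd's idea \cite{Ll}. The analytic disc is modelled on proofs of Bochner's tube theorem. Lemma~\ref{lem:two} is a version of the double cone theorem of Vladimirov and Borchers \cite{Bo}, for which we give a direct proof.

\section{Applications}\label{sec:app}

\subsection{The Anderson model on the lattice}\label{sub:lattice}
Let $H(\omega)=A+\lambda V^\omega$ on $\ell^2(\Z^d)$, with $\lambda>0$ and $\mu$ arbitrary. Put $\cN_\lambda(I):=\expect\{\chi_I(H(\omega))(0,0)\}$ and consider the open set
\[
\mathcal R:=\{(E,\lambda)\in\R\times(0,\infty):\ \dist(E,\lambda\sing\mu)>2d\}\,.
\]
For finite $\Lambda\subset\Z^d$, let $H_\Lambda(\omega)$ be the restriction of the matrix $H(\omega)$ to $\Lambda$. Let $\partial\Lambda$ be the set of sites of $\Lambda$ with a neighbor outside $\Lambda$.

\textbf{Discussion of the results.}
\begin{itemize}
\item The closest earlier result is that of Kaminaga, Krishna and Nakamura \cite{KKN}. They also assume only local analyticity of $\mu$, but need large disorder. Differentiability in the localized regime is proved in \cite{DKM}, and for some correlated potentials at large disorder in \cite{DFS}.
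\item If $\mu$ has a density which is real analytic on $\R$, for instance a Gaussian one, then $\mathcal R$ contains all energies and all $\lambda>0$. We need no positivity of the density, no uniform strip of analyticity and no moments.
\item Suppose $\mu$ is supported in $[-\frac12,\frac12]$ and has an analytic density in the interior. Then $\mathcal R$ contains the wedge $|E|<\lambda/2-2d$. For the uniform distribution, the expansion of \cite{ET,KKN} applies when $\lambda$ is a large enough multiple of $d$. At $E=0$ its termwise bound requires $\lambda>2\pi d$, while we need $\lambda>4d$. For $d=3$ these thresholds are about $18.8$ and $12$. The critical disorder found numerically, about $16.5$ \cite{SO}, lies between them.
\item Let $\mu=(1-p)\mu_1+p\mu_2$, with $\mu_1$ arbitrary, $\mu_2$ Gaussian and $p>0$ as small as we like. The density of states is then analytic outside $\lambda\supp\mu_1+[-2d,2d]$. If $\mu_1$ has atoms, bounds in terms of the modulus of continuity of $\mu$, as in \cite{Sab}, do not tend to zero with $|I|$.
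\end{itemize}

\begin{thm}\label{thm:lattice}
On $\mathcal R$ the measure $\cN_\lambda$ has a density which is jointly real analytic in $(E,\lambda)$. In particular \textup{(\ref{eq:main})} holds. For each $(E,\lambda)\in\mathcal R$ there are $C,c>0$ such that
\[
\Big|\lim_{\varepsilon\downarrow0}\expect\{(H(\omega)-E-i\varepsilon)^{-1}(x,y)\}\Big|\le Ce^{-c|x-y|}
\]
and, for all finite $\Lambda$ and all intervals $I\subset(E-c,E+c)$,
\[
\big|\expect\{\tr\chi_I(H_\Lambda(\omega))\}-|\Lambda|\,\cN_\lambda(I)\big|\le C\,|\partial\Lambda|\,|I|\,.
\]
\end{thm}

\begin{proof}
Fix $(E_0,\lambda_0)\in\mathcal R$. Hypotheses (A) hold at the energy $E_0/\lambda_0$ with $K=2d/\lambda_0$. For $(z,\lambda)$ near $(E_0,\lambda_0)$, with $z\in\HH$ and $\lambda$ real,
\[
\expect\{(H(\omega)-z)^{-1}\}=-\lambda^{-1}\cG\big(\lambda^{-1}(A-z)+E_0/\lambda_0\big)\,.
\]
The right side is holomorphic in a full complex neighborhood of $(E_0,\lambda_0)$, so Stieltjes inversion gives the first claim. The decay is Theorem~\ref{thm:2}(3), applied to the distribution of $\lambda\omega_0$.

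For the last claim, apply Theorem~\ref{thm:2} to the graphs $\Lambda$ and $\Z^d$, with the same $\delta$. For $x\in\Lambda$, the difference $\overline G_\Lambda(z)(x,x)-\overline G(z)(x,x)$ is bounded by $2/\delta$ on $|z-E|<\delta$. By the Combes--Thomas estimate it is $O(e^{-c\dist(x,\Lambda^c)})$ where $\im z\ge\delta/4$. The two-constants theorem extends this bound, with a smaller $c$, to $|z-E|\le\delta/2$. Now take imaginary parts, sum over $x$ and integrate over $I$.
\end{proof}

\subsection{The Bethe lattice}
Let $A$ be the adjacency operator of the regular tree of degree $b+1$, so that $\|A\|=2\sqrt b$. Define $\cN_\lambda$ as above, with $0$ any fixed vertex. Analyticity was known for distributions close to the Cauchy distribution \cite{AK} and at large disorder \cite{Ka}. Mobility edges are known to exist for a class of unbounded potentials when $b$ is large \cite{AL}.

\begin{thm}
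For every $\mu$ and $b$, the measure $\cN_\lambda$ has a jointly real analytic density on $\{(E,\lambda):\lambda>0,\ \dist(E,\lambda\sing\mu)>2\sqrt b\}$. If $\sing\mu=\emptyset$, this density is analytic across every mobility edge.
\end{thm}

\begin{proof}
Repeat the first paragraph of the previous proof with $K=2\sqrt b/\lambda_0$.
\end{proof}

\subsection{Quantum graphs with random vertex coupling}
Give the edges of $\Z^d$ lengths $l_e\in[l_{\min},l_{\max}]\subset(0,\infty)$. Let $H(\omega)$ act as $-f''$ on the edges, on functions which are continuous at each vertex $\alpha$ and whose outgoing derivatives there sum to $\omega_\alpha f(\alpha)$. Localization for this model is studied in \cite{KP}, and a Wegner bound at low energies is given in \cite{Sab}. For $z$ outside $D_0:=\bigcup_{j\ge1}[\pi^2j^2/l_{\max}^2,\pi^2j^2/l_{\min}^2]$, define a local operator on $\ell^2(\Z^d)$ by
\[
(M(z)u)(\alpha):=\sum_{e=\{\alpha,\beta\}}\frac{\sqrt z}{\sin(l_e\sqrt z)}\big(u(\beta)-\cos(l_e\sqrt z)\,u(\alpha)\big)\,.
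\]

\begin{thm}
Let $E\in\R\setminus D_0$, and suppose the convex hull of $\sigma(M(E))$ does not meet $\sing\mu$. Then $\expect\{(H(\omega)-z)^{-1}\}$ continues holomorphically from $\HH$ to a neighborhood of $E$. Hence all averaged spectral measures have analytic densities near $E$.
\end{thm}

\begin{proof}
Krein's formula (see \cite{KP}) reads
\[
(H(\omega)-z)^{-1}=(H^{\mathrm D}-z)^{-1}+\Gamma(z)(V^\omega-M(z))^{-1}\Gamma(\bar z)^*\,.
\]
Here $H^{\mathrm D}$ has Dirichlet conditions at all vertices, and $\Gamma(z)u$ solves $-f''=zf$ with vertex values $u$. Only the middle factor is random, and the other terms are holomorphic near $E$. For $z\in\HH$, the operator $\im M(z)=(\im z)\Gamma(z)^*\Gamma(z)$ is strictly positive. Choose an interval $[e-K,e+K]\supseteq\sigma(M(E))$ disjoint from $\sing\mu$, and apply Theorem~\ref{thm:1} at the energy $e$ to $T=e-M(z)$.
\end{proof}

\section{Proofs of the general theorems}\label{sec:proofs}

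\subsection{Setting}\label{sub:setting}
Hypothesis (A.3) persists if $K$ is slightly increased. It therefore suffices to construct $\cG$ on the set $\|T\|<K$, $\|\im T\|<\delta$, for some $\delta<K$. Put $v_\alpha:=E-\omega_\alpha$, write $v$ for multiplication by $(v_\alpha)$, and from now on let $\mu$ be the distribution of $v_\alpha$. We have to continue $\expect\{(v-T)^{-1}\}$.

Fix $K<r_0<r<r_1$ such that $\mu$ has an analytic density $\rho$ on a neighborhood of $[-r_1,r_1]$. If $\rho$ vanishes on $[-r_1,r_1]$, then $|v_\alpha|\ge r_1$ almost surely and the Neumann series proves the theorem. Otherwise the set $Z$ of zeros of $\rho$ in $(-r,r)$ is finite. Put
\[
\cO:=(-r,r)\setminus Z\,,\qquad \varpi(t):=\rho(t)\,(1-t^2/r^2)\,\chi_{(-r,r)}(t)\,.
\]
The weight $\varpi\ge0$ is continuous on $\hat\R$ and is positive exactly on $\cO$.

We identify the unit disc with $\HH$, and $\T$ with $\hat\R$, through $t(\zeta):=i(1-\zeta)/(1+\zeta)$. We write $f[\zeta]:=f(t(\zeta))$, coordinatewise if there are several variables. A Herglotz function $f$ on $\HH^m$ has a \emph{boundary measure} on $\T^m=\hat\R^m$, namely the weak limit of $\im f[s\tau]\,\dd\tau$ as $s\uparrow1$.

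We now define certain enlargements of the product of half-planes. Let $\Lambda$ be a finite graph with degrees at most $D$, and let $h\in[-K,K]^\Lambda$. Later $h$ will be the real part of the diagonal of $T$. For $\gamma\in\Lambda$, let
\[
\xi_\gamma=\xi_\gamma(t_\gamma):=\frac{r_0^2-h_\gamma^2}{h_\gamma-t_\gamma}\,.
\]
This is an automorphism of $\HH$. The \emph{block} $B=B_\alpha$ is the ball of radius $2$ about $\alpha\in\Lambda$, and $B'$ is the ball of radius $1$. For $\gamma\in B'$, let $\cD_{\alpha,\gamma}$ be the set of $t\in\hat\C^B$ such that
\[
t_\gamma\ne h_\gamma\,,\qquad t_\beta\in\HH\ \text{ for }\beta\ne\gamma\,,\qquad t_\beta+\xi_\gamma\in\HH\ \text{ for }\beta\sim\gamma\,.
\]
This set contains $\HH^B$ and is convex in the coordinates $(\xi_\gamma,(t_\beta)_{\beta\neq\gamma})$. Thus $\cD_\alpha:=\bigcup_{\gamma\in B'}\cD_{\alpha,\gamma}$ is open and connected. Finally, $\cD^n_\alpha$ is the union of $\HH^B$ and the subsets of the $\cD_{\alpha,\gamma}$ on which
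\begin{equation}\label{eq:Dn}
|\xi_\gamma|<n\,,\qquad |t_\beta|<n\ \text{ and }\ \im t_\beta>(\im\xi_\gamma)_-+\tfrac1n\ \text{ for all }\beta\sim\gamma\,.
\end{equation}
Here $x_-:=\max(-x,0)$.

\subsection{Rigidity of Herglotz functions}

\begin{lem}\label{lem:two}
Let $0<a_0<a_1$ and let $F$ be Herglotz on $\HH^2$. Suppose $F$ extends holomorphically to a neighborhood of
\[
\mathcal S:=\{(s,s')\in\R\times\hat\R:\ |s|<a_1,\ |s'-s|>a_0\}
\]
and is real on $\mathcal S$. Then $F$ does not depend on $s'$.
\end{lem}

\begin{proof}
Fix $a\in(a_0,a_1)$ and $c\in(-a,a)$. The function
\[
\phi(s):=\frac{s^2-a^2}{s-c}=s+c+\frac{a^2-c^2}{c-s}
\]
maps $\HH$ to $\HH$. So $g_k(s):=F(s,k\phi(s))$ is Herglotz for every $k>0$. Since $(\pm a,0)\in\mathcal S$, it is holomorphic near $\pm a$ and real on the real axis there. By Stieltjes inversion, its Nevanlinna measure gives $(-a,a)$ the mass
\[
\frac1\pi\im\int_{\mathcal C}g_k(s)\,\dd s\,,
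\]
where $\mathcal C$ is the upper semicircle from $-a$ to $a$. The integrand is jointly holomorphic in $(k,s)$ near $(0,\infty)\times\mathcal C$, endpoints included. Hence the mass is real analytic in $k>0$.

For $k\ge1$, the function $k\phi(s)-s$ increases from $a$ to $+\infty$ on $[-a,c)$, and from $-\infty$ to $-a$ on $(c,a]$. The graph of $k\phi$ over $[-a,a]$ then lies in $\mathcal S$, and the mass is zero. By analyticity it is zero for all $k>0$. Each $g_k$ therefore extends by reflection to the disc $|s|\le a$.

For $0<k\le1$, the $g_k$ are uniformly bounded on a fixed neighborhood of $\pm a$. Being Herglotz, they are then locally uniformly bounded on $\HH$. Hence they are uniformly bounded on the circle $|s|=a$, and $g_k'(c)$ stays bounded as $k\downarrow0$. In the coordinate $y=-1/s'$ we have
\[
g_k'(c)=\partial_sF+\frac{1}{k(a^2-c^2)}\,\partial_yF\qquad\text{at }(s,y)=(c,0)\,.
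\]
It follows that $\partial_yF=0$ at this point. For $s=c$, the function $F$ is holomorphic near $y=0$, real for real $y$, and has non-negative imaginary part for $y\in\HH$. Such a function is constant if it has a real critical point. As $c$ was arbitrary, $\partial_{s'}F\equiv0$.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $f$ be Herglotz on $\cD_\alpha$, and suppose its boundary measure vanishes on $\cO^B$. Then $f$ does not depend on $t_\alpha$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:herglotz}(1), there are constants $c_{\beta,u}\ge0$ such that
\begin{equation}\label{eq:poles}
f=f_1+\sum_{\beta\in B}\sum_{u\in Z}\frac{c_{\beta,u}}{u-t_\beta}\qquad\text{on }\HH^B\,,
\end{equation}
where $f_1$ is Herglotz and its boundary measure vanishes on $(-r,r)^B$. By Lemma~\ref{lem:herglotz}(2), $f_1$ extends holomorphically across $(-r,r)^B$ and is real there. Fix $\gamma\in B'$.

We first show that $c_{\gamma,u}=0$ if $u\ne h_\gamma$. Take a real point $t^0$ with $t^0_\gamma=u$ and $t^0_\beta\in\cO$ for $\beta\ne\gamma$. By convexity, (\ref{eq:poles}) continues to the part of $\cD_{\alpha,\gamma}$ near $t^0$. Approach $t^0$ along $t_\beta=t^0_\beta+2i\varepsilon$, $\xi_\gamma=\xi_\gamma(u)-i\varepsilon$. Then
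\[
0\le\im f=-c_{\gamma,u}\,\xi_\gamma'(u)/\varepsilon+O(1)\,,
\]
and $\xi'_\gamma(u)>0$, so $c_{\gamma,u}=0$. The terms with $\beta=\gamma$ in (\ref{eq:poles}) thus reduce to $c_\gamma\xi_\gamma$ for some $c_\gamma\ge0$.

Next we show that $f_1$ does not depend on $t_\gamma$. The map $\xi_\gamma+h_\gamma$ sends $\hat\R\setminus(-r,r)$ onto
\[
\Big[\frac{rh_\gamma-r_0^2}{r-h_\gamma},\ \frac{rh_\gamma+r_0^2}{r+h_\gamma}\Big]\,.
\]
Since $r_0<r$, this interval lies in $[-a_0,a_0]$ for some $a_0<r$. This inequality is what makes the interval in (A.3) long enough. Fix $a_1\in(a_0,r)$ and real numbers $e_\beta$ with $|e_\beta|<r-a_1$. Let $F(s,s')$ be the value of $f$ at
\begin{equation}\label{eq:slice}
t_\beta=e_\beta+s\quad(\beta\ne\gamma)\,,\qquad \xi_\gamma=s'-s-h_\gamma\,.
\end{equation}
The substitution (\ref{eq:slice}) maps $\HH^2$ into $\cD_{\alpha,\gamma}$, so $F$ is Herglotz. It also maps $\mathcal S$ into $(-r,r)^B$.

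Formula (\ref{eq:poles}) applies to $F$ where $\im s'>\im s>0$. By analytic continuation, it applies on the part of $\HH^2$ near any point of $\mathcal S$. So $F$ extends across $\mathcal S$ with real values, apart from the term $c_\gamma s'$ and finitely many terms $c/(s_0-s)$ with $|s_0|<a_1$. These are exactly the terms which Lemma~\ref{lem:herglotz}(1) removes at $s'=\infty$ and $s=s_0$. Subtracting them leaves a Herglotz function to which Lemma~\ref{lem:two} applies. Hence $\partial_{s'}F=c_\gamma$. Varying the $e_\beta$, we see that $\partial f_1/\partial t_\gamma$ vanishes on an open subset of $\R^B$, and so vanishes identically.

We have shown that $f=\sum_{\gamma\in B'}c_\gamma\xi_\gamma+f_2$, where $f_2$ depends only on the variables in $B\setminus B'$. This identity continues to $\cD_{\alpha,\alpha}$. Take $\xi_\alpha=-iy$, $t_\beta=2iy$ for $\beta\sim\alpha$, and all other variables equal to $i$. As $y\to+\infty$ we get $0\le\im f=-c_\alpha y+O(1)$. Hence $c_\alpha=0$.
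\end{proof}

\subsection{The block inequality}
By Lemma~\ref{lem:conj}, we can fix smooth real functions $\sigma,k$ of mean zero on $\T$, and a constant $C_\sigma$, such that
\begin{equation}\label{eq:sigma}
|\sigma|\le C_\sigma\varpi\,,\qquad k\ge1-C_\sigma\varpi\,,\qquad i\int g\sigma\,\dd\tau=\int gk\,\dd\tau
\end{equation}
for every $g$ holomorphic near the closed unit disc. By a \emph{density} we now mean a continuous real function on $\T$ with integral $1$. It may change sign.

In the next lemma, the negative part at the center may exceed the distance $\eta$ to the boundary by an arbitrary factor $M$.

\begin{lem}\label{lem:block}
For every $M>0$ there are $n$ and $\eta_0>0$, independent of $\Lambda$, $h$ and $\alpha$, with the following property. Let $0<\eta<\eta_0$, and let $(p_\beta)_{\beta\in B}$ be densities with
\[
p_\alpha\ge\varpi-M\eta\,,\qquad p_\beta\ge\varpi\quad\text{for }\beta\ne\alpha\,.
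\]
Then every bounded holomorphic function $f$ on $\cD^n_\alpha$ satisfies
\[
\Big|\int_{\T^B}f[(1-\eta)\tau]\prod_{\beta\in B}p_\beta(\tau_\beta)\,\dd\tau\Big|\le\sup_{\cD_\alpha^n}|f|\,.
\]
\end{lem}

\begin{proof}
It suffices to show that the integral has non-negative imaginary part whenever $f$ is Herglotz on $\cD^n_\alpha$. Indeed, we may then apply this to $i(\sup|f|-e^{i\theta}f)$ for every $\theta$.

Suppose this fails for each $n$, with some $\eta=\eta_n\to0$ and some Herglotz $f=f_n$. There are finitely many rooted blocks up to isomorphism. After passing to a subsequence, the block is fixed and the values of $h$ on it converge. We suppress the index $n$ and put $s_\eta:=1-\eta$. We may assume $\re f[0]=0$. With the variable at $\alpha$ written first, define
\[
g(\zeta,s):=\int f[s_\eta\zeta,\,s\tau']\prod_{\beta\ne\alpha}p_\beta(\tau_\beta)\,\dd\tau'\,,\qquad|\zeta|<1/s_\eta,\ |s|<1\,.
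\]
This function is Herglotz, because $p_\beta\ge0$ for $\beta\ne\alpha$. Put
\[
m(s):=\im g(0,s)\,,\quad L(s):=\int\im g(\tau,s)\,\varpi(\tau)\,\dd\tau\,,\quad Y(s):=\int g(\tau,s)\,\sigma(\tau)\,\dd\tau\,.
\]
Then $m$ and $L$ are positive harmonic, and $Y$ is holomorphic. By (\ref{eq:sigma}) and the mean value property,
\begin{equation}\label{eq:Y}
|\im Y|\le C_\sigma L\,,\qquad m\le\re Y+C_\sigma L\,.
\end{equation}
Our assumption gives $0>\int\im g(\tau,s_\eta)p_\alpha(\tau)\,\dd\tau\ge L(s_\eta)-M\eta\,m(s_\eta)$. Thus
\begin{equation}\label{eq:fail}
\ell:=L(s_\eta)/\eta<M\,m(s_\eta)\,.
\end{equation}
We rescale $f$ so that $\max(\ell,m(0))=1$, and show that both numbers tend to zero.

\emph{Step 1.} Harnack's inequality gives $L(s)\le2\ell(1-s)$ for $0\le s\le s_\eta$. A non-negative harmonic function $u$ on the disc satisfies $|\nabla u(s)|\le2u(s)/(1-|s|)$. Applying this to $L$ and to $C_\sigma L+\im Y$, we get
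\begin{equation}\label{eq:lip}
|Y'(s)|\le\frac{6C_\sigma L(s)}{1-s}\le12\,C_\sigma\qquad\text{for }0\le s\le s_\eta\,.
\end{equation}

\emph{Step 2.} Let $\cD_\alpha$ be the domain defined by the limit of $h$. Each of its compact subsets lies in the domain of $f_n$ for large $n$. Since $|f_n[0]|=m(0)\le1$, a subsequence converges locally uniformly to a Herglotz function $f_\infty$ on $\cD_\alpha$. The measures $\im f_n[s_\eta\tau]\,\dd\tau$ have mass at most $1$. Their Fourier coefficients converge to those of the boundary measure of $f_\infty$, so they converge weakly to it. Moreover,
\[
\int\im f_n[s_\eta\tau]\prod_{\beta\in B}\varpi(\tau_\beta)\,\dd\tau\le L(s_\eta)\le\eta\to0\,.
\]
The boundary measure of $f_\infty$ thus vanishes on $\cO^B$. By Lemma~\ref{lem:rigid}, $f_\infty$ does not depend on the variable at $\alpha$.

\emph{Step 3.} Fix $s\in[0,1)$. By Step 2, each Taylor coefficient of $g(\cdot,s)$ of positive order tends to zero. By Carath\'eodory's inequality, these coefficients are bounded by $2m(s)\le4/(1-s)$. Since $\sigma$ has mean zero and summable Fourier coefficients, $Y(s)\to0$. This holds for each fixed $s<1$, so (\ref{eq:lip}) gives $Y(s_\eta)\to0$ as well.

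By (\ref{eq:Y}), $m(s_\eta)\le\re Y(s_\eta)+C_\sigma\eta\to0$. Hence $\ell\to0$ by (\ref{eq:fail}). Using (\ref{eq:Y}) again, $m(0)\le\re Y(0)+2C_\sigma\ell\to0$. This contradicts the normalization.
\end{proof}

\subsection{From blocks to the whole graph}
Call $X\subseteq\Lambda$ \emph{separated} if the blocks $B_\alpha$, $\alpha\in X$, are disjoint. For such a set, let $\cD^n_X\subset\hat\C^\Lambda$ be the product of the $\cD^n_\alpha$, $\alpha\in X$, and of one copy of $\HH$ for each remaining site.

\begin{prp}\label{prp:product}
For every $M_0>0$ there are $n$ and $\eta_0>0$, independent of $\Lambda$ and $h$, with the following property. Let $F$ be holomorphic on $\HH^\Lambda$. Suppose that for each separated $X$ it extends holomorphically to $\cD^n_X$ with $|F|\le1$. If $0<\eta<\eta_0$ and $p$ is a density with $p\ge2\varpi-M_0\eta$, then
\[
\Big|\int_{\T^\Lambda}F[(1-\eta)\tau]\prod_{\alpha\in\Lambda}p(\tau_\alpha)\,\dd\tau\Big|\le1\,.
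\]
\end{prp}

\begin{proof}
A ball of radius $4$ has at most $J:=(D+1)^4$ sites. A greedy coloring therefore partitions $\Lambda$ into separated sets $X_1,\dots,X_J$, some possibly empty. For $0<b<1$ put
\[
\phi_j(u):=2i\Big(1-\frac{1+bue^{-2\pi ij/J}}{1-bue^{-2\pi ij/J}}\Big)\,,\qquad|u|\le1\,.
\]
Then $\phi_j(0)=0$. On $\T$ we have $\im\phi_j=2(1-P_j)$, where $P_j$ is a Poisson kernel centered at $e^{2\pi ij/J}$. Fix $b=b(J)$ so close to $1$ that, for each $u\in\T$, we have $\im\phi_j(u)\ge1$ for all $j$ with at most one exception. Set $w_j:=M_0\eta\,\phi_j$ and
\[
\Phi(u):=\int F[(1-\eta)\tau]\prod_{j=1}^J\prod_{\alpha\in X_j}\big(p+w_j(u)\sigma\big)(\tau_\alpha)\,\dd\tau\,.
\]
This function is holomorphic near the closed disc, and $\Phi(0)$ is the integral to be estimated. By the maximum principle, it suffices to bound $\Phi(u)$ for $u\in\T$.

By the identity in (\ref{eq:sigma}), applied in one variable at a time, we may replace $p+w_j\sigma$ by the real density
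\[
p_j:=p+(\re w_j)\,\sigma+(\im w_j)\,k\,.
\]
Since $|w_j|\le C\eta$, every $p_j$ satisfies $p_j\ge\varpi-M\eta$, with $M$ depending only on $M_0,J,\sigma,k$. If $\im\phi_j(u)\ge1$ and $\eta$ is small, the inequalities in (\ref{eq:sigma}) give more:
\[
p_j\ge2\varpi-M_0\eta+\im w_j-2C_\sigma|w_j|\,\varpi\ge\varpi\,.
\]
So there is a separated set $X=X_{j_0}$ outside which all the densities are at least $\varpi$.

Take $n$ and $\eta_0$ from Lemma~\ref{lem:block}, decreasing $\eta_0$ if necessary. Integrate over the blocks $B_\alpha$, $\alpha\in X$, one at a time. By that lemma, each integration leaves a function which is holomorphic and bounded by $1$ on the product of the remaining domains. The sites outside these blocks carry probability densities. Hence $|\Phi(u)|\le1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:1}}\label{sub:proof1}
The singular part of $\mu$ cannot be moved off the real axis. Instead we bend the half-plane, so that this part lies in its interior. For small $\kappa>0$ let
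\[
\Psi(t):=\frac{t+i\kappa r^2}{1+i\kappa t}\,,\qquad q(v):=(1-\kappa^2r^2)\im v+\kappa(|v|^2-r^2)\,.
\]
With $c_0:=-i(1-\kappa^2r^2)/(2\kappa)$ and $R:=(1+\kappa^2r^2)/(2\kappa)$, a computation gives
\begin{equation}\label{eq:q}
q(v)=\kappa(|v-c_0|^2-R^2)=|1-i\kappa v|^2\,\im\Psi^{-1}(v)\,.
\end{equation}
Thus $\Psi(\HH)$ is the exterior of the circle $|v-c_0|=R$. This circle passes through $\pm r$ and runs slightly above $(-r,r)$.

Let $\nu$ be the complex measure obtained from $\mu$ by replacing $\rho(v)\,\dd v$ on $[-r,r]$ by $\rho(v)\,\dd v$ on the upper arc from $-r$ to $r$. It is carried by the closure of $\Psi(\HH)$. By Cauchy's theorem, $\nu$ and $\mu$ agree on bounded functions holomorphic near the closed upper half-plane.

\begin{lem}\label{lem:single}
There is $C_0>0$ such that for each small $\kappa$ there is a density $p\ge2\varpi-C_0\kappa$ with
\[
\int g\,\dd\nu=\int_\T g(\Psi[\tau])\,p(\tau)\,\dd\tau
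\]
for all $g$ holomorphic near the closure of $\Psi(\HH)$ in $\hat\C$.
\end{lem}

\begin{proof}
Let $S(y):=\int(v-y)^{-1}\dd\mu(v)$ for $\im y<0$. Shifting the contour continues $S$ to a neighborhood of $[-r_1,r_1]$, with $\im S=-\pi\rho$ on this interval. For small $\kappa$, it is therefore holomorphic near the disc $|y-c_0|\le R$. On the boundary circle put
\[
p_0(y):=1+2\re\big((y-c_0)S(y)\big)\,.
\]
The Taylor expansion of $S$ at $c_0$ shows that, for all $j\ge0$, the mean of $(y-c_0)^{-j}p_0(y)$ over the circle equals
\[
\int(v-c_0)^{-j}\,\dd\mu=\int(v-c_0)^{-j}\,\dd\nu\,.
\]
Each $g$ as in the statement is a uniformly convergent series in these powers. So $\int g\,\dd\nu$ is the mean of $gp_0$.

The image of $\dd\tau$ under $\Psi[\cdot]$ is harmonic measure at $y_0:=\Psi(i)=i+O(\kappa)$. Its density with respect to normalized arc length is $q(y_0)/(\kappa|y-y_0|^2)$, and $q(y_0)=1+O(\kappa)$. The identity thus holds with
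\[
p(\tau):=\frac{\kappa\,|y-y_0|^2}{q(y_0)}\,p_0(y)\,,\qquad y=\Psi(t),\quad t=t(\tau)\,.
\]
If $|t|\le r_1$, then $y=t+O(\kappa)$ and $2\kappa(y-c_0)=i+O(\kappa)$. Hence
\[
p=\pi(1+t^2)\rho(t)+O(\kappa)\ge2\varpi-C\kappa\,.
\]
If $|t|>r_1$, then $\varpi(t)=0$, $|y|\ge(r+r_1)/2$ and $\im y<0$. The integral formula for $S$ applies and, with (\ref{eq:q}), gives
\[
p_0(y)=\int\frac{v^2-r^2}{|v-y|^2}\,\dd\mu(v)\ge-\frac{r^2}{(|y|-r)^2}\,.
\]
So $p\ge-C\kappa$ in this case too.
\end{proof}

We now fix the constants. Put
\[
c_1:=\frac{r^2-r_0^2}{8(1+r_0^2)}\,,\qquad\eta:=c_1\kappa\,,
\]
and take $n,\eta_0$ from Proposition~\ref{prp:product} with $M_0:=C_0/c_1$. They do not depend on $\kappa$. Define a M\"obius map $\Theta$ by $\Theta[\zeta]:=\Psi[\zeta/(1-\eta)]$. As $\kappa\to0$, it tends to the identity uniformly on the sphere. The set $\Theta(\HH)$ contains the closure of $\Psi(\HH)$.

For $t=t(\zeta)$ we have $1-|\zeta|^2=4\im t/|t+i|^2$. So if $|\zeta|<1/(1-\eta)$ and $\eta\le1/4$, then $\im t\ge-\eta|t+i|^2$. By (\ref{eq:q}), it follows for small $\kappa$ that
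\begin{equation}\label{eq:margin}
q(v)\ge-\eta\,|(1+\kappa)v+i(1-\kappa r^2)|^2\ge-4\eta(1+|v|^2)\qquad\text{for finite }v\in\Theta(\HH)\,.
\end{equation}

\begin{lem}\label{lem:resolvent}
For each small $\kappa$ there is $\delta>0$, independent of $\Lambda$, with the following property. Let $T$ be local on $\ell^2(\Lambda)$ with $\|T\|<K$ and $\|\im T\|<\delta$, and let $h_\alpha:=\re T(\alpha,\alpha)$. For each separated $X$, the map
\[
t\mapsto(v-T)^{-1}\,,\qquad v_\alpha=\Theta(t_\alpha)\,,
\]
is holomorphic on $\cD^n_X$ and has norm at most $\delta^{-1}$.
\end{lem}

\begin{proof}
By Riemann's theorem on removable singularities, we may assume that all $v_\alpha$ are finite. Take $\delta<r_0-K$, and suppose that $(v-T)\psi=\varphi$ with $\|\psi\|=1$ and $\|\varphi\|\le\delta$. We derive a contradiction by estimating $Q:=\sum_\alpha q(v_\alpha)|\psi_\alpha|^2$ from both sides. Since $\|v\psi\|\le r_0$ and $\im\langle v\psi,\psi\rangle\le2\delta$,
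\begin{equation}\label{eq:upper}
Q\le2\delta-\kappa(r^2-r_0^2)\,.
\end{equation}

Consider a block of $X$ on which $t\notin\HH^B$. Then (\ref{eq:Dn}) holds for some $\gamma\in B'$. Put $\xi:=\xi_\gamma(v_\gamma)$. If $\kappa$ is small in terms of $n$, then
\[
|\xi|\le2n\,,\qquad\im v_\beta\ge(\im\xi)_-+\tfrac1{2n}\quad\text{for }\beta\sim\gamma\,.
\]
The equation at $\gamma$ reads
\[
(v_\gamma-h_\gamma)\psi_\gamma=W:=\sum_{\beta\sim\gamma}T(\gamma,\beta)\psi_\beta+e_\gamma\,,\qquad e_\gamma:=\varphi_\gamma+i\,\psi_\gamma\im T(\gamma,\gamma)\,.
\]
Let $b:=r_0^2-h_\gamma^2$ and $N:=\sum_{\beta\sim\gamma}|\psi_\beta|^2$. We have $\sum_{\beta\sim\gamma}|T(\gamma,\beta)|^2\le K^2-h_\gamma^2\le(K/r_0)^2b$, so $|W|^2\le bN+C|e_\gamma|^2$. Moreover,
\[
\im v_\gamma\,|\psi_\gamma|^2=\frac{\im\xi}{b}\,|W|^2\,,\qquad|\psi_\gamma|^2=\frac{|\xi|^2}{b^2}\,|W|^2\,.
\]
Write $\sum'$ for the sum over $\gamma$ and its neighbors. Since $b\ge r_0^2-K^2$, we obtain
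\[
{\sum}'\im v_\beta\,|\psi_\beta|^2\ge\frac N{2n}-C_n|e_\gamma|^2\,,\qquad{\sum}'|\psi_\beta|^2\le C_n(N+|e_\gamma|^2)\,.
\]
As $q(v)\ge(1-\kappa^2r^2)\im v-\kappa r^2$, this gives $\sum'q(v_\beta)|\psi_\beta|^2\ge-C_n'|e_\gamma|^2$ for small $\kappa$.

The sums $\sum'$ from different blocks involve disjoint sets of sites, and $\sum_\gamma|e_\gamma|^2\le4\delta^2$. At every other site (\ref{eq:margin}) applies. Hence
\[
Q\ge-4\eta(1+r_0^2)-4C_n'\delta^2=-\tfrac12\kappa(r^2-r_0^2)-4C_n'\delta^2\,.
\]
For small $\delta$ this contradicts (\ref{eq:upper}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Fix $\kappa$ so small that the two lemmas apply and $\eta<\eta_0$. Take $\delta<K$ as in Lemma~\ref{lem:resolvent}. For a finite graph $\Lambda$ define
\[
\cG_\Lambda(T):=\int_{\T^\Lambda}(v-T)^{-1}\prod_\alpha p(\tau_\alpha)\,\dd\tau\,,\qquad v_\alpha=\Psi[\tau_\alpha]=\Theta[(1-\eta)\tau_\alpha]\,.
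\]
This is holomorphic in $T$. By Lemma~\ref{lem:resolvent}, Proposition~\ref{prp:product} applies to $\delta\langle(v-T)^{-1}\varphi,\varphi'\rangle$ for any unit vectors $\varphi,\varphi'$. Hence $\|\cG_\Lambda(T)\|\le\delta^{-1}$.

By Lemma~\ref{lem:single}, applied in each variable, $\cG_\Lambda(T)=\int(v-T)^{-1}\dd\nu^{\otimes\Lambda}$. If $\im T\le-\varepsilon$, the integrand is holomorphic and bounded near the product of the closed upper half-planes. We may then replace each $\nu$ by $\mu$, which gives $\cG_\Lambda(T)=\expect\{(v-T)^{-1}\}$. This proves the theorem for finite graphs.

In general, exhaust $\cI$ by finite sets $\Lambda$ and let $T_\Lambda$ be the compression of $T$. Suppose first that $\im T\le-\varepsilon$. The operators $(v-T_\Lambda)^{-1}\chi_\Lambda$ have norm at most $1/\varepsilon$. If $\psi$ is supported in $\Lambda$, they send $(v-T)\psi$ to $\psi$. The finitely supported vectors are a core for $v$, so these operators converge strongly to $(v-T)^{-1}$. By dominated convergence, $\cG_\Lambda(T_\Lambda)\to\expect\{(v-T)^{-1}\}$ weakly.

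For any other admissible $T$, consider the complex line through $T$ and $-i\delta/2$. It meets the admissible set in a convex open set, and we have convergence near $-i\delta/2$. By Vitali's theorem, $\cG_\Lambda(T_\Lambda)$ converges weakly to an operator $\cG(T)$ of norm at most $\delta^{-1}$. The limit is bounded and weakly holomorphic on complex lines, hence holomorphic.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:2}}\label{sub:proof2}
\begin{proof}
For (1), take $\overline G(z):=-\cG(T)$ with $T=H_0-(z-E)$. For (2), let $g(z):=\langle\overline G(z)\varphi,\varphi\rangle$. Stieltjes inversion gives the claim with $n_\varphi(z):=\big(g(z)-\overline{g(\bar z)}\big)/2\pi i$.

For (3), let $\theta:=\min(\dist(\cdot,\beta),L)$ with $L>0$, and put $T_a:=e^{a\theta}Te^{-a\theta}$. The Schur test gives $\|T_a-T\|\le DK(e^a-1)=\delta/4$. So $T_a\in\mathcal T$ for $|z-E|<\delta/2$. If moreover $\im z>\delta/4$, then $\im T$ and $\im T_a$ are both strictly negative, and therefore
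\[
\cG(T_a)=e^{a\theta}\cG(T)e^{-a\theta}\,.
\]
This identity extends to $|z-E|<\delta/2$ by analyticity. Take the entry $(\alpha,\beta)$, use $\|\cG(T_a)\|\le\delta^{-1}$, and let $L\to\infty$.
\end{proof}

\section{Appendix}

\subsection{Herglotz functions of several variables}
The imaginary part of a Herglotz function on $\HH^m$ is the Poisson integral of its boundary measure \cite[Chapter 2]{Ru1}. We used two standard consequences.

\begin{lem}\label{lem:herglotz}
Let $f(t_1,t')$ be Herglotz on $\HH^m$.
\begin{enumerate}[\rm(1)]
\item For $u\in\R$, the limit $c:=\lim_{\varepsilon\downarrow0}(-i\varepsilon)f(u+i\varepsilon,t')$ is a non-negative constant. The function $f-c/(u-t_1)$ is Herglotz. Its boundary measure is at most that of $f$ and does not charge $\{t_1=u\}$. The same holds for $u=\infty$, with $c:=\lim_{y\to\infty}f(iy,t')/(iy)$ and the function $f-ct_1$.
\item If the boundary measure vanishes on an open box $U\subset\R^m$, then $f$ extends holomorphically to a neighborhood of $U$ and is real on $U$.
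\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $t'$. By the Nevanlinna representation in $t_1$, the limit $c(t')\ge0$ exists, and subtracting the pole leaves a Herglotz function of $t_1$ with no atom at $u$. For $\varepsilon\le1$ we have $\varepsilon|f(u+i\varepsilon,t')|\le C_u|f(i,t')|$, so $c$ is holomorphic in $t'$. Being real, it is constant. The first marginal of a boundary measure is the boundary measure of the restriction to $t'=(i,\dots,i)$, so no mass remains on $\{t_1=u\}$. For $u=\infty$, substitute $-1/t_1$ for $t_1$.

(2) The Poisson representation shows that $\im f(x+iy)\to0$ as a distribution on $U$ when $y\to0$ in $(0,\infty)^m$. Also, $f$ grows at most polynomially in the $1/y_j$, so it has a distributional boundary value. Thus $f(t)$ and $\overline{f(\bar t)}$, defined on opposite wedges, have the same boundary value on $U$. The edge-of-the-wedge theorem \cite{Ru2} states that two such functions have a common holomorphic extension to a neighborhood of $U$.
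\end{proof}

\subsection{A pair of conjugate functions}

\begin{lem}\label{lem:conj}
There are smooth real functions $\sigma,k$ of mean zero on $\T$ which satisfy \textup{(\ref{eq:sigma})}.
\end{lem}

\begin{proof}
Write $\tau=e^{i\theta}$. Take a smooth $\chi\ge0$ with compact support in $\cO$ and $\int\chi\,\dd\tau=2$. Let $\sigma:=-\dd\chi/\dd\theta$ and let $k$ be its conjugate function. Then $\sigma+ik$ extends holomorphically to the disc and vanishes at $0$. Hence $\int g(\sigma+ik)\,\dd\tau=0$, which is the identity in (\ref{eq:sigma}). Outside $\supp\chi$, integration by parts gives
\[
k(\theta)=\int_0^{2\pi}\frac{\chi(\theta')}{2\sin^2((\theta-\theta')/2)}\,\frac{\dd\theta'}{2\pi}\ge1\,.
\]
On $\supp\chi$ the weight $\varpi$ has a positive lower bound. Both inequalities therefore hold for large $C_\sigma$.
\end{proof}

\end{document}
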